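\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsfonts,mathrsfs}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\Sc}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fcl}{F_{\mathrm{cl}}}
\newcommand{\QGF}{Q^{\mathrm{GF}}}
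\newcommand{\Loc}{\mathrm{Loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\nor}{nor}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\gh}{gh}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Imag}{Im}

\begin{document}
\title[Convergence in $\mathcal{N}=4$ Yang-Mills theory]{Convergence of the planar expansion in $\mathcal{N}=4$ supersymmetric Yang-Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct four-dimensional $\mathcal{N}=4$ supersymmetric Yang-Mills theory, in every order of the $1/N$ expansion, as an analytic function of the 't~Hooft coupling near zero. Working with ribbon graphs in the Batalin-Vilkovisky formalism, we obtain a family of effective interactions that is fixed by the renormalization group and satisfies the quantum master equation for the gauge symmetry and all sixteen supersymmetries. Its perturbation series converges in every genus, on a disc that does not depend on the genus, and the genus $g$ term is bounded by a constant times $(2g)!$. We deduce that the dilatation operator on the gauge-invariant local operators of any given dimension has a convergent expansion. The argument includes proofs that there are no anomalies and that the beta function vanishes.
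\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{Ham1,Ham2}, Hamilton developed a version of Costello's effective field theory \cite{Cos} in which a single `noncommutative' theory, built from ribbon graphs, generates a gauge theory at every rank $N$. He quantized Chern-Simons theory in this setting, and suggested that Yang-Mills theory should be treated in the same way in order to study its large $N$ behavior.

The interactions of that framework are formal power series. One of the main reasons for passing to large $N$ is the hope that they will then cease to be formal, since there are only exponentially many ribbon graphs of a given genus. In this paper we prove that this happens for the central example of the string/gauge theory correspondence, the maximally supersymmetric Yang-Mills theory on $\R^4$.

\subsection{Background}

\subsubsection{Planar expansions}

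The expansion of a gauge theory in powers of $\kappa=1/N^2$, at a fixed value of the coupling $\lambda\propto g_{\mathrm{YM}}^2N$, is due to 't~Hooft \cite{tH74}. Planar graphs were counted in this context in \cite{KNN}, and 't~Hooft showed in \cite{tH82} that the sum of those without divergent subgraphs converges. Planar theories that are massive and asymptotically free were then constructed by 't~Hooft \cite{tH83} and Rivasseau \cite{Riv}; see also \cite{GN}. In those theories the coupling runs, and the renormalized series is shown to be Borel summable rather than convergent. For massless gauge theories, renormalization with Ward identities has been carried out rigorously as a formal series in \cite{Cos,FHH}.

\subsubsection{The $\mathcal{N}=4$ theory}

Physical arguments that the coupling of $\mathcal{N}=4$ Yang-Mills theory does not run were given in \cite{SW,Man,BLN}, and its anomalies and finiteness were studied by algebraic renormalization in \cite{Whi,BBS}. It is therefore expected that its planar perturbation series has a positive radius of convergence; see \cite[\S 4.5]{DDDP}. This agrees with formulas that have been proposed for particular observables on the basis of integrability \cite{BES}. If the theory is dual to a string theory \cite{Mal}, one also expects its genus $g$ term to grow like $(2g)!$, as in \cite{She}. We know of no proof of either expectation.

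\subsubsection{Convergence and scale invariance}

Our main result is Theorem \ref{thm_main}. It provides a number $\lambda_*>0$ and an effective interaction
\[ F(\lambda)=\sum_{g,\ell\geq 0}\kappa^g\lambda^{\ell}F_{g,\ell}, \qquad \|F_{g,\ell}\|\leq C\,(2g)!\,\lambda_*^{-\ell}, \]
where one norm controls all numbers of external legs and all momenta. For $|\lambda|<\lambda_*$, this interaction satisfies the quantum master equation for gauge symmetry and supersymmetry. It is also a fixed point of the renormalization group, up to the usual rescaling of the fields, and so it describes the theory at arbitrarily short and arbitrarily long scales. Its Taylor series is the only formal solution of the master equation and the renormalization group equation with our normalization of the coupling.

Theorem \ref{thm_operators} gives the corresponding result for local operators. In particular, every planar scaling dimension is a convergent Puiseux series in $\lambda$, and the dimension of the Konishi operator is a convergent power series in each genus.

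The proof has three parts. First, one step of the renormalization group is a holomorphic map of Banach spaces, simultaneously in all genera. We may then look for a fixed point with the implicit function theorem, as is done for fermionic models in \cite{GMR}. This cannot be done outright, because the equations are overdetermined, so we insert two error terms: a local counterterm and a change in the coupling. Second, the counterterm vanishes because there is no anomaly. We show this by descending to the variety of square-zero supercharges, where a comparison of weights eliminates almost every cochain. The use of this variety is borrowed from the pure spinor literature \cite{MS,ESaW}. Third, the same descent ties the running of the coupling to the anomalous dimension of a quadratic operator in the scalar fields, and this vanishes because the operator is the superpartner of a conserved current. That mechanism goes back to \cite{SW} and is closest to \cite{BBS}; we prove it here within the renormalization scheme for which we have estimates.

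We should be clear about what is not proved. We do not sum over the genus, reach strong coupling, or construct correlation functions satisfying the Osterwalder-Schrader axioms. Our coupling is defined by a Wilsonian normalization condition, and we do not compare it with the coupling of dimensional reduction. Note however that the statement that one planar dimension is a convergent Puiseux series in the anomalous part of another (nonconstant) one does not involve a choice of coupling.

\subsection{Layout of the paper}

Section \ref{sec_free} describes the fields and propagators, and Section \ref{sec_classical} computes the obstruction cohomology. The estimates for the renormalization group flow are in Section \ref{sec_flow}, and its relation to the quantum master equation is in Section \ref{sec_quantum}. The main theorems are stated and proved in Section \ref{sec_main}. A short appendix counts ribbon graphs.

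\subsection{Notation and conventions}

We work over $\C$, with the Koszul sign rule. The symbol $\tr$ denotes $N^{-1}$ times the trace of an $N$-by-$N$ matrix. We treat $\kappa$ as a formal variable, and write
\[ \K:=\Bigl\{\,\sum_{g\geq0}a_g\kappa^g \;:\; \sum_{g\geq 0}\frac{|a_g|}{(2g)!}<\infty\Bigr\}. \]
This is a Banach algebra, since $(2g)!\,(2h)!\leq(2g+2h)!$. For $p\in\C^4$ we write $p^2=\sum p_\mu^2$, while $|p|$ is the Hermitian norm. Indices $\mu,\nu$ run from $1$ to $4$ and indices $i,j$ on the gauge field run from $1$ to $10$.

\section{The free theory} \label{sec_free}

\subsection{Fields and symmetries}

Write $\R^{10}=\R^4\oplus\R^6$ and let $S_+$ be a complex half-spin representation of $\Spin(10)$. The fields are matrix-valued functions on $\R^4$: a ghost $c$, a ten-dimensional vector $A_i$, a spinor $\psi\in S_+$, and their antifields. The last six components of $A$ are the scalars, denoted by $\phi$. There is also a constant commuting ghost $\eps\in S_+$ for supersymmetry. The ghost numbers and dimensions are as follows, and $c$, $\psi$ and $A^*$ are odd.
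\[
\begin{array}{c|ccccccc}
 & c & A & \psi & A^* & \psi^* & c^* & \eps \\ \hline
\gh & 1 & 0 & 0 & -1 & -1 & -2 & 1 \\
\delta & 0 & 1 & 3/2 & 3 & 5/2 & 4 & -1/2
\end{array}
\]
A derivative has dimension one. We will often use the fact that $\delta':=\delta+\gh$ lies in $[1,2]$ for every field, and equals $1/2$ for $\eps$.

Let $\cG$ be the preimage of $S(O(4)\times O(6))$ in $\Spin(10)$, and let $\det$ be the character of $\cG$ given by the determinant on $\R^4$. \emph{Charge conjugation} replaces every field by minus its transpose. We say that a functional is \emph{invariant} if it is fixed by $\cG$ and is even under charge conjugation.

The classical action, with numerical coefficients suppressed, is
\begin{multline*}
S=\int_{\R^4}\tr\Bigl(F_{ij}F_{ij}+\psi\Gamma_iD_i\psi+A_i^*D_ic+\psi^*[c,\psi]+c^*[c,c]\\
+A_i^*\,\eps\Gamma_i\psi+F_{ij}\,\psi^*\Gamma_{ij}\eps+(\eps\Gamma_i\eps)(\psi^*\Gamma_i\psi^*)+(\eps\psi^*)^2+(\eps\Gamma_i\eps)\,c^*A_i\Bigr),
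\end{multline*}
where $D_i=\partial_i+[A_i,-]$, $F_{ij}$ is the curvature, and $\partial_i=0$ for $i>4$. It is invariant, and its integrand has ghost number zero and dimension four. Write $S=S_0+I$, where $S_0$ is quadratic in the fields. The interaction $I$ is made of commutators, so it depends only on the traceless parts of the fields. Let $\cQ:=\{S_0,-\}$, which is a linear differential operator that depends polynomially on $\eps$.

We take the following from \cite[\S 3]{ESW}, by dimensional reduction from ten dimensions.

\begin{theorem}
The coefficients in $S$ may be chosen so that $\frac12\{S,S\}$ is the Hamiltonian of the translation by a nonzero multiple $v_\mu$ of $\eps\Gamma_\mu\eps$. Equivalently,
\begin{equation} \label{eqn_CME}
\cQ^2=v\cdot\partial \qquad\text{and}\qquad \cQ I+\tfrac12\{I,I\}=0.
\end{equation}
\end{theorem}

\subsection{Heat kernels and propagators}

Let $Q$ be the value of $\cQ$ at $\eps=0$. On the four-dimensional gauge field it is the complex $\Omega^0\to\Omega^1\to\Omega^3\to\Omega^4$ with differentials $d$, $d{*}d$ and $d$. Let $\QGF$ be the operator of the Feynman gauge, which is $(d^*,*,d^*)$ on this complex, the identity from $\phi^*$ to $\phi$, and the Dirac operator on the spinors. We normalize these pieces so that $[Q,\QGF]=p^2$. The operator $\QGF$ is invariant and self-adjoint. It does not square to zero, but we will not need it to.

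\begin{defi}
Set $H:=[\cQ,\QGF]$. Let $K_L$ be the kernel of $e^{-LH}$, and let $P(L,L')$ be the kernel of
\[ \frac12\int_L^{L'}\bigl(\QGF e^{-tH}+e^{-tH}\QGF\bigr)\,dt. \]
We identify operators with kernels by means of the pairing between fields and antifields, using the signs of \cite[\S 2.1]{Ham2}.
\end{defi}

\begin{lemma} \label{lem_kernels}
These kernels are symmetric, polynomial in $\eps$, and entire functions of the momentum $q$. They satisfy
\begin{equation} \label{eqn_homotopy}
\cQ K_L=0 \qquad\text{and}\qquad \cQ P(L,L')=K_L-K_{L'}.
\end{equation}
On the strip $|\Imag q|\leq1$, the kernels $K_1$ and $P(1,L')$ have Gaussian decay, and the entry of $P(0,1)$ joining two fields with weights $\delta_1'$ and $\delta_2'$ is $O\bigl((1+|q|)^{\delta_1'+\delta_2'-4}\bigr)$.
\end{lemma}

\begin{proof}
Since $\cQ^2$ commutes with $\QGF$, the self-adjoint operator $H$ commutes with $\cQ$. This gives the symmetry and \eqref{eqn_homotopy}. The difference $H-q^2$ is divisible by $\eps$. Each factor of $\eps$ shifts the ghost number of a field by one, so $(H-q^2)^4=0$. Hence $e^{-tH}$ is $e^{-tq^2}$ times a polynomial in $t$, $q$ and $\eps$, which gives the Gaussian decay.

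An entry of $P(0,1)$ is a sum of monomials of some degree $k$ in $q$ and $r$ in $\eps$, multiplied by $\int_0^1t^le^{-tq^2}dt=O((1+|q|)^{-2l-2})$. Counting dimension and ghost number gives $k-2l-2=\delta_1'+\delta_2'-4-r/2$.
\end{proof}

\section{Classical BV-geometry} \label{sec_classical}

In this section we compute the cohomology that controls the quantization.

\subsection{Local words}

A \emph{letter} is a component of a traceless field or of one of its derivatives. Let $\cA$ be the space spanned by nonempty products of traces of words in these letters, subject to graded commutativity and to the cyclic symmetry of each trace. Every trace contains at least two letters. When the number of letters is bounded and $N$ is large, these are precisely the $SL_N$-invariant polynomials without constant term.

The operator $\s:=\cQ+\{I,-\}$ acts on $\cA[\eps]$ by formulas that do not involve $N$. It preserves the dimension, and $\s^2=v\cdot\partial$. It is therefore a differential on the space of local functionals
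\[ \Loc:=\cA[\eps]/\partial\cA[\eps]. \]
Since $\delta'>0$, these spaces are finite-dimensional in each ghost number and dimension. We write $\n$ for the operator that counts the letters.

\subsection{Descent}

Introduce four odd variables $\xi_\mu$ of ghost number one and dimension minus one, and set $\cP:=\C[\eps]/(v_1,\ldots,v_4)$.

Under $\Spin(4)\times\Spin(6)=SL_2\times SL_2\times SL_4$, the spinor $\eps$ splits into a $2$-by-$4$ matrix and a $4$-by-$2$ matrix, and the $v_\mu$ are the entries of their $2$-by-$2$ product. Since $4\geq2+2$, the theory of harmonics in the stable range \cite[\S 3]{HTW} tells us two things. The ring $\C[\eps]$ is a free module over the polynomial ring $\C[v]$. Also, the part of $\cP$ of degree $r$ is
\begin{equation} \label{eqn_harmonics}
\cP_r=\bigoplus_{|\alpha|+|\beta|=r}V_\alpha\otimes V_\beta\otimes V_{(\alpha_1,\alpha_2,-\beta_2,-\beta_1)},
\end{equation}
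where $\alpha$ and $\beta$ are partitions with at most two parts, and the factors are irreducible representations of $GL_2$, $GL_2$ and $GL_4$ with the indicated highest weights.

\begin{lemma} \label{lem_descent}
Give $\cA[\eps,\xi]$ the differential $\s+\xi\cdot\partial-v\cdot\partial/\partial\xi$. Then
\begin{equation} \label{eqn_descent}
\Loc\longleftarrow\cA[\eps,\xi]\longrightarrow\cA\otimes\cP
\end{equation}
are quasi-isomorphisms, where the left arrow takes the coefficient of $\xi_1\xi_2\xi_3\xi_4$, and the right arrow sets $\xi$ and $v$ to zero. The left arrow lowers the ghost number by four, raises the dimension by four, and twists the action of $\cG$ by $\det$.
\end{lemma}

\begin{proof}
The three terms of the differential change the degree in $\xi$ by $0$, $1$ and $-1$. This degree is bounded, so we may filter by it in either direction. In one direction the leading term is $\xi\cdot\partial$. A word with $n\geq1$ letters has a coefficient that is a polynomial in their momenta $p_1,\ldots,p_n$, on which $\partial$ acts as multiplication by $\sum p_k$. The Koszul complex of these four linear forms has cohomology only in top degree, and this remains true after taking coinvariants of the finite groups that permute the letters. In the other direction the leading term is the Koszul differential of the regular sequence $v_1,\ldots,v_4$.
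\end{proof}

We write weights of $\Spin(6)$ as $(w_1,w_2,w_3)$, so that the scalars $Z_k$ and $\bar Z_k$ have the weights $\pm e_k$. The six internal components of $\eps\Gamma\eps$ form a vector $u+\bar u$, where $u$ is quadratic in one chiral half of $\eps$ and $\bar u$ in the other. Set $y:=u\cdot\phi$ and $\bar y:=\bar u\cdot\phi$. An element of $\cG$ with $\det=-1$ exchanges $y$ and $\bar y$.

\begin{lemma} \label{lem_reduced}
Consider the part of $\cA\otimes\cP$ on which $\cG$ acts through $\det$ and which is even under charge conjugation. It vanishes in negative dimension. In dimension zero, it has the following bases in ghost numbers three, four and five:
\[ \bigl\{\tr((y-\bar y)c)\bigr\},\qquad\bigl\{\tr((y-\bar y)c^2),\ \tr(y^2-\bar y^2)\bigr\},\qquad\emptyset. \]
The differential of the first element has a nonzero coefficient on $\tr((y-\bar y)c^2)$.
\end{lemma}

\begin{proof}
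The $GL_4$ weight $(a_1,a_2,a_3,a_4)$ has $w_1=(a_1+a_2-a_3-a_4)/2$. By \eqref{eqn_harmonics}, every irreducible representation of $\Spin(6)$ in $\cP_r$ has a highest weight with $w_1=r/2$, and so does its dual. An invariant element of $\cA\otimes\cP_r$ therefore requires a word with $w_1=r/2$. If the total dimension is at most zero, then this word has dimension at most $r/2$. But every letter satisfies $w_1\leq\delta$, with equality only for the undifferentiated letters $Z_1$ and $c$. Hence the total dimension is zero, and the word consists of $r/2$ letters $Z_1$ and some letters $c$.

Such words are invariant under $\Spin(4)$, so they must be paired with $\Spin(4)$-invariants in $\cP_r$. By the first fundamental theorem for $SL_2$, these are polynomials in $u$ and $\bar u$. By \eqref{eqn_harmonics}, those of a given bidegree form the traceless symmetric tensors of rank $r/2$. Our cochains are thus products of traces of words in $y$, $\bar y$ and $c$, in which it does not matter which scalars receive the bars. They must be odd under the exchange of $y$ and $\bar y$.

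Now $y$ and $\bar y$ have ghost number two, and $\tr c^2=0$. This leaves the elements listed, together with $\tr((y-\bar y)c^3)$ and $\tr((y^2-\bar y^2)c)$ in ghost number five. The last two are odd under charge conjugation. Finally, the part of $\s$ without $\eps$ acts by $c\mapsto-c^2$ and $\phi\mapsto-[c,\phi]$, up to a common factor, and this sends $\tr(\phi c)$ to $\tr(\phi c^2)$.
\end{proof}

\subsection{Deformations and anomalies}

Let $\mathfrak{X}$ be the space of invariant local functionals of ghost number minus one and dimension at most four. Such a functional has total weight $\delta'\leq3$, so it is a combination
\[ X=\int\tr\bigl(x_AA_\mu^*A_\mu+x_\phi\phi^*\phi+x_\psi\psi^*\psi+x_cc^*c\bigr). \]
With suitable signs, $\s X$ is the change in $S$ when each field is rescaled by the corresponding $1+x$ and its antifield inversely.

\begin{defi}
For an invariant local functional of ghost number zero and dimension at most four, let $\nor\in\C^5$ list its coefficients on
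\[ \tr(\partial_\mu A_\nu\partial_\mu A_\nu),\quad\tr(\partial_\mu\phi\,\partial_\mu\phi),\quad\tr(\psi\Gamma_\mu\partial_\mu\psi),\quad\tr(A_\mu^*\partial_\mu c),\quad\tr(A^*_\mu[A_\mu,c]), \]
each divided by the corresponding coefficient of $S$.
\end{defi}

\begin{theorem} \label{thm_cohomology}
The invariant part of $\Loc$ is acyclic in dimensions less than four. In dimension four, $H^1$ vanishes and $H^0$ is spanned by the nonzero class of $(\n-2)I$. The space $Z^0$ of cocycles of ghost number zero is mapped isomorphically to $\C^5$ by $\nor$, and
\begin{equation} \label{eqn_cocycles}
\C\oplus\mathfrak{X}\longrightarrow Z^0,\qquad(z,X)\longmapsto z(2-\n)I+\s X
\end{equation}
is an isomorphism.
\end{theorem}

\begin{proof}
Lemmas \ref{lem_descent} and \ref{lem_reduced} give the acyclicity, the vanishing of $H^1$, and $\dim H^0=1$. The operator $\n-2$ is a derivation of the bracket that commutes with $\cQ$, so $(\n-2)I$ is a cocycle by \eqref{eqn_CME}. The composite of \eqref{eqn_cocycles} with $\nor$ is
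\[ (z,X)\longmapsto(2x_A,\ 2x_\phi,\ 2x_\psi,\ x_c-x_A,\ x_c-z). \]
This is bijective, and the remaining statements follow.
\end{proof}

\section{The renormalization group flow} \label{sec_flow}

\subsection{Spaces of interactions}

Let
\[ \D_n:=\Bigl\{p\in(\C^4)^n:\sum p_k=0,\ \sum|\Imag p_k|<1\Bigr\}. \]
For $\sigma\in\mathbb{S}_n$, let $\tr_\sigma$ be the product of the normalized traces along the cycles of $\sigma$. Write $\hat\Phi$ for the Fourier transform of the collection of all fields.

\begin{defi}
A \emph{functional} is a series of fixed ghost number
\[ F=\sum_{g\geq0}\sum_{n\geq1}\sum_{\sigma\in\mathbb{S}_n}\kappa^g\int_{\sum p_k=0}F_{g,\sigma}(p)\,\tr_\sigma\bigl(\hat\Phi(p_1),\ldots,\hat\Phi(p_n)\bigr). \]
The kernels $F_{g,\sigma}$ are holomorphic on $\D_n$ and equivariant under relabelling. Their values are multilinear forms in the components of the fields, with coefficients in $\C[\eps]$. A \emph{local operator} is defined in the same way, except that its kernels are holomorphic on $\D_{n+1}$, with an additional momentum $p_0$ that is not carried by a field.

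We always discard terms without fields. We also require that the coefficient of each $\kappa^g$ depend only on the traceless parts of the fields, for all $N$. This is a closed linear condition, and it forces $n\geq2$.
\end{defi}

On a local operator, $\partial$ acts as multiplication by $-\sqrt{-1}\,p_0$, and $\int$ denotes restriction to $p_0=0$. The local operators and functionals with polynomial kernels make up $\cA[\eps]\otimes\K$ and $\Loc\otimes\K$. Each term in the Taylor expansion of a kernel at $p=0$ therefore has a dimension.

For $\rho>0$ and $a\geq1$, let $\B_{\rho,a}$ be the Banach space defined by the norm
\[ \|F\|_{\rho,a}:=\sum_{g,n,\sigma}\frac{\rho^{n-2}}{(2g)!}\sup_p|F_{g,\sigma}(p)|\,e^{-a(|p_1|+\cdots+|p_n|)}, \]
where $|F_{g,\sigma}(p)|$ is the sum of the absolute values of all coefficients. We use the same notation for each ghost number, and for local operators. These spaces grow when $\rho$ decreases or $a$ increases. We write $\B_\infty$ for their union.

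\subsection{Feynman amplitudes}

Let $P$ be a symmetric kernel. Take $m\geq1$ vertices, each carrying one of the terms of $F$, and let $\sigma$ be the disjoint union of their permutations. A \emph{graph} on these vertices is a partial matching $\m$ of their legs that connects all of them. We regard $\m$ as an involution, and write $|\m|$ for its number of pairs. The loop number and genus of the graph are defined by
\begin{equation} \label{eqn_genus}
\ell(\m):=|\m|-m+1,\qquad\cyc(\sigma\m)=\cyc(\sigma)+|\m|-2(m-1)-2g(\m),
\end{equation}
where $\cyc$ counts cycles. The amplitude is obtained by placing $P$ on each pair and integrating over the loop momenta. The unmatched legs are given the first return permutation of $\sigma\m$, and the result is averaged over relabellings.

\begin{defi}
We define
\[ W_\lambda(F,P):=\sum_{m\geq1}\frac1{m!}\sum_{\text{terms of }F}\ \sum_{\m}\lambda^{\ell(\m)}\kappa^{g(\m)}\,(\text{amplitude of }\m). \]
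\end{defi}

At $\kappa=N^{-2}$, a count of index loops shows that this is the usual sum of connected Feynman graphs for the weight $\exp(N^2F/\lambda)$ and the matrix covariance $\lambda P/N$. In particular, it depends only on the traceless parts of the fields. It is the flow of \cite[\S 4.2]{Ham2}, after setting the parameters there to $\nu=\lambda$ and $\gamma=\lambda^2\kappa$ and rescaling the traces.

Let $\|P\|_a$ be the larger of the supremum of $|P(q)|e^{2a|q|}$ over $|\Imag q|\leq1$ and its integral over $\R^4$. Set $C_0:=54$.

\begin{prop} \label{prop_estimate}
The series for $W_\lambda(F,P)$ converges absolutely in $\B_{\rho/C_0,a}$, and is holomorphic in $(\lambda,F)$, provided that
\[ C_0^2\|P\|_a\|F\|_{\rho,a}<1\qquad\text{and}\qquad\|P\|_a|\lambda|<(\rho/C_0)^2. \]
The same is true of its derivatives with respect to $F$, in the direction of functionals of any ghost number and at most one local operator.
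\end{prop}

\begin{proof}
Choose a spanning tree of the graph, and take the momenta on the remaining edges as real integration variables. The imaginary part of the momentum on a tree edge is then the sum of those of the external momenta on one side of it. The branches at a vertex are disjoint, so the momenta at each vertex lie in the domain of its kernel. For a local operator, we count $p_0$ as an external momentum. We bound the tree edges by their suprema and integrate the others. The amplitude is thus holomorphic, and its weighted supremum is at most $\|P\|_a^{|\m|}$ times the product of those of the vertices.

Let $\rho':=\rho/C_0$. If the vertices have $n_1,\ldots,n_m$ legs and $n$ are left unmatched, then $n-2=\sum(n_k-2)-2\ell$. Each loop therefore contributes a factor $\|P\|_a|\lambda|/\rho'^2<1$. By Lemma \ref{lem_count}, the sum of $\|\kappa^{g(\m)}\|$ over all graphs is at most $m!\,C_0^{\sum n_k}$. The whole series is then bounded by
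\[ \sum_{m\geq1}\|P\|_a^{m-1}\bigl(C_0^2\|F\|_{\rho,a}\bigr)^m. \]
This bounds each multilinear term separately, and so it also bounds the derivatives.
\end{proof}

\subsection{The tree-level flow}

Fix $M:=128$, so that $M>2C_0$. We abbreviate $W_\lambda(F,P(1,M^2))$ to $W_\lambda(F)$. Let $\Sc$ be the rescaling that returns the length scale $L=M^2$ to $L=1$. It replaces a component $F(p)$ of a kernel by $M^{4-\delta_0}F(p/M)$, where $\delta_0$ is the total dimension of its fields and its factors of $\eps$. For a local operator we use $M^{-\delta_0}$ instead.

\begin{lemma} \label{lem_classical}
The sum over trees $\Fcl:=W_0(I,P(0,1))$ satisfies $\|\Fcl\|_{\rho,a}=O(\rho)$, uniformly in $a\geq1$. It is fixed by $\Sc W_0$, and it differs from $I$ by Taylor terms of dimension at least six.
\end{lemma}

\begin{proof}
Give a leg of momentum $q$ the weight $(1+|q|)^{2-\delta'}\geq1$. A term of $I$ has at least three legs and total weight $\delta'$ equal to four. It can therefore contain a derivative only when it has exactly three legs, each with $\delta'=1$. Hence each vertex is bounded by a constant times the product of the weights of its legs. By Lemma \ref{lem_kernels}, each edge is bounded after multiplication by the weights of its two ends. A tree with $m$ vertices is thus bounded by $C^m\prod(1+|p_k|)$, and it has at least $m+2$ legs. The estimate now follows from Lemma \ref{lem_count}.

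Coloring the edges of a tree shows that $W_0(\Fcl)=W_0(I,P(0,M^2))$, and $\Sc$ takes this to $\Fcl$ by homogeneity. Finally, each Taylor term of $P(L,L')$ contains a positive power of $L$ or $L'$, which have dimension minus two. Attaching a vertex of dimension four by an edge therefore raises the dimension by at least two.
\end{proof}

From now on, $\rho$ is always taken small enough, depending on $a$, for Proposition \ref{prop_estimate} to apply near $(0,\Fcl)$. Let $\Lambda_0:=\Sc\circ DW_0(\Fcl)$ be the linearized flow.

\begin{prop} \label{prop_spectrum}
The map $\Sc:\B_{\rho/C_0,a}\to\B_{2\rho,a}$ is bounded. On the local operators in $\B_{\rho,a}$, the following hold for each $\delta$:
\begin{enumerate}
\item The operator $\Lambda_0-M^{-\delta}$ is invertible on the subspace of operators all of whose Taylor terms have dimension greater than $\delta$.
\item The point $M^{-\delta}$ is not an accumulation point of the spectrum. Its spectral subspace is an eigenspace, whose elements have no Taylor terms of dimension less than $\delta$. Taking the terms of dimension $\delta$ identifies it with that part of $\cA[\eps]\otimes\K$.
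\end{enumerate}
The same holds for functionals, with $M^{4-\delta}$ and $\Loc$ in place of $M^{-\delta}$ and $\cA[\eps]$.
\end{prop}

\begin{proof}
Since $\delta'\geq1$ for every field, the factor that $\Sc$ applies to a kernel with $n$ legs and ghost number $k$ is at most $M^{4+k-n}$. The norm of $\Sc$ on such kernels is therefore $O((2C_0/M)^n)$.

Trees have genus zero, so $\Lambda_0$ acts in the same way on the coefficient of each power of $\kappa$. We may thus restrict to the coefficient of $\kappa^0$, where we claim that $\Sc$ is compact. By the preceding bound, it suffices to fix $n$. The map $p\mapsto p/M$ takes bounded subsets of $\D_n$ to relatively compact ones, where Montel's theorem applies. On the region $\sum|p_k|>R$ we gain a factor $e^{-a(1-1/M)R}$. This proves the claim, and so $\Lambda_0$ is compact.

As in Lemma \ref{lem_classical}, $\Lambda_0$ multiplies a Taylor term of dimension $\delta$ by $M^{-\delta}$, and adds terms of higher dimension. The eigenvalue of an eigenvector is therefore determined by its Taylor term of lowest dimension. Now (1) follows from the Fredholm alternative. On the finite-dimensional quotient by the subspace in (1), the operator $\Lambda_0$ is block triangular with distinct scalar blocks, and this gives (2).
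\end{proof}

\section{Quantum BV-geometry} \label{sec_quantum}

\subsection{The quantum master equation}

As in \cite[\S 5.1]{Ham2}, let $\{F,G\}_L$ be the sum of the graphs that join $F$ to $G$ by one edge carrying $K_L$. Let $\Delta_LF$ be the sum of the graphs with one vertex and one such edge, weighted by $\kappa^{g(\m)}$. The overall sign is chosen so that $\{-,-\}_0$ is the classical bracket. From now on we omit the subscript when $L=1$. The proof of Proposition \ref{prop_estimate} shows that the bracket and $\Delta$ are bounded from $\B_{\rho,a}$ to $\B_{\rho/C_0,a}$. The operators $\cQ$ and $\partial$ are polynomial in the momenta, and are bounded into $\B_{\rho/C_0,2a}$.

\begin{defi}
Set
\[ \Ob_\lambda(F):=\cQ F+\tfrac12\{F,F\}+\lambda\Delta F\qquad\text{and}\qquad d_F:=\cQ+\{F,-\}+\lambda\Delta. \]
We say that $F$ satisfies the \emph{quantum master equation} if $\Ob_\lambda(F)=0$.
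\end{defi}

At $\eps=0$ this equation expresses gauge invariance. Its terms of higher order in $\eps$ say that the supercharges act on the theory, with the correct anticommutators.

\begin{prop} \label{prop_QMEflow}
We have $d_F\Ob_\lambda(F)=0$ and $d_F^2=v\cdot\partial+\{\Ob_\lambda(F),-\}$, where $v\cdot\partial$ is zero on functionals. Furthermore,
\begin{equation} \label{eqn_QMEflow}
\Ob_\lambda(\Sc W_\lambda(F))=\Sc\,DW_\lambda(F)\bigl[\Ob_\lambda(F)\bigr],
\end{equation}
and $\Ob_0(\Fcl)=0$.
\end{prop}

\begin{proof}
The first two identities follow from \eqref{eqn_CME} and the Batalin-Vilkovisky relations \cite[\S 5.1]{Ham2}, which use only that $K_1$ is odd, symmetric and $\cQ$-closed.

For \eqref{eqn_QMEflow} we recall the argument of \cite[\S 5.2]{Ham2}. Apply $\cQ$ to an amplitude with propagator $P(L,L')$. By the Leibniz rule and \eqref{eqn_homotopy}, we get a sum over graphs with a marked vertex carrying $\cQ F$, and a sum over graphs with a marked edge carrying $K_{L'}-K_L$. Those in which the marked edge carries $K_{L'}$ cancel against $\frac12\{W,W\}_{L'}$ when this edge is separating, and against $\lambda\Delta_{L'}W$ when it is not. In the others, contracting the marked edge produces a marked vertex carrying $\frac12\{F,F\}_L+\lambda\Delta_LF$. This argument uses neither the compactness of spacetime nor the equation $\cQ^2=0$, and Proposition \ref{prop_estimate} justifies the rearrangements. Now take $(L,L')=(1,M^2)$ and rescale. The same argument for trees, with $(L,L')=(0,1)$, deduces $\Ob_0(\Fcl)=0$ from \eqref{eqn_CME}.
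\end{proof}

\subsection{Renormalization of the fields and the coupling}

A fixed point of the flow can only be expected up to a rescaling of the fields \cite{Weg}. Given a small $X\in\mathfrak{X}\otimes\K$, let $G_X(F)$ be the value at $t=1$ of the solution of
\[ \partial_tF_t=d_{F_t}X=\cQ X+\{F_t,X\},\qquad F_0=F. \]
Here $\Delta X$ does not appear because it contains no fields. Since $X$ is quadratic, the flow of $\{-,X\}$ is composition with a linear change of the fields $U_t$. This is a Fourier multiplier, of norm at most $e^{Ct\|X\|}$ on the strip. Explicitly,
\[ G_X(F)=F\circ U_1+\int_0^1(\cQ X)\circ U_t\,dt. \]
By Proposition \ref{prop_QMEflow}, $\partial_t\Ob_\lambda(F_t)=\{\Ob_\lambda(F_t),X\}$. Hence $\Ob_\lambda(G_XF)=\Ob_\lambda(F)\circ U_1$.

Given a small $z\in\K$, set $E_z:=e^{z(2-\n)}$. This commutes with $\Sc$ and $G_X$, and counting legs gives
\begin{equation} \label{eqn_coupling}
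E_zW_\lambda(F)=W_{e^{2z}\lambda}(E_zF),\qquad E_z\Ob_\lambda(F)=\Ob_{e^{2z}\lambda}(E_zF).
\end{equation}
Thus $E_z$ changes the coupling from $\lambda$ to $e^{2z}\lambda$. The composite $E_zG_X$ multiplies each leg by a factor close to one, so it is a holomorphic family of maps from $\B_{2\rho,a}$ to $\B_{\rho,a}$.

\begin{defi}
The \emph{renormalization map} is
\[ \cR(\lambda,F,z,X):=E_zG_X\Sc W_\lambda(F). \]
It is holomorphic near $(0,\Fcl,0,0)$, with $F$ and $\cR$ both in $\B_{\rho,a}$. We write $\Lambda$ for its derivative with respect to $F$, which acts on functionals and on local operators.
\end{defi}

Combining the identities above, we have
\begin{equation} \label{eqn_RQME}
\Ob_{e^{2z}\lambda}\bigl(\cR(\lambda,F,z,X)\bigr)=\Lambda\Ob_\lambda(F).
\end{equation}
This is an identity between sums of graphs, so it may be differentiated in $F$ in the direction of functionals of any degree and one local operator. Suppose that $\Ob_\lambda(F)=0$. Differentiating once shows that $\Lambda$ is a chain map from $d_F$ to $d_{\cR}$. Differentiating twice shows that, for cocycles $\Xi$ and $\cO$,
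\begin{equation} \label{eqn_bracket}
\Lambda\{\Xi,\cO\}=\{\Lambda\Xi,\Lambda\cO\}\quad\text{modulo coboundaries.}
\end{equation}
Moreover, the derivative of $\cR$ with respect to $X$ is a coboundary. Indeed, by Duhamel's formula, the derivative of $G_X(F)$ in a direction $X'$ is
\[ \int_0^1(d_{F_t}X')\circ U_{1-t}\,dt=d_{F_1}\int_0^1X'\circ U_{1-t}\,dt. \]

\subsection{Normalization}

Let $T$ be the bounded map that keeps the Taylor terms of dimension at most four of an invariant functional. Its target $\Loc_{\leq4}\otimes\K$ has finite rank in each ghost number. The operator $\Lambda_0$ preserves $\Ker T$. So does $d_{\Fcl}$ at $\lambda=0$, and it induces a differential $\tilde\s$ on $\Loc_{\leq4}$ that equals $\s$ plus terms that raise the dimension.

By Theorem \ref{thm_cohomology}, and since $\mathfrak{X}$ lies in dimension four, we have $H^1(\Loc_{\leq4},\tilde\s)=0$, and the cocycles of ghost number zero are again $Z^0$. In particular,
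\begin{equation} \label{eqn_splitting}
\Loc^0_{\leq4}=Z^0\oplus\Ker(\nor).
\end{equation}
We fix a linear projection $\Pi$ of $\Loc^1_{\leq4}$ onto the coboundaries.

\begin{defi}
An invariant functional $F$ of ghost number zero is \emph{normalized} if $\nor(TF-I)=0$.
\end{defi}

This condition fixes the normalization of the fields and the meaning of $\lambda$.

\section{Noncommutative $\mathcal{N}=4$ Yang-Mills theory} \label{sec_main}

\subsection{The main theorem}

\begin{theorem} \label{thm_main}
There are numbers $\rho,\lambda_*,C>0$, and holomorphic maps $F(\lambda)\in\B_{\rho,1}$ and $X(\lambda)\in\mathfrak{X}\otimes\K$ on the disc $|\lambda|<\lambda_*$, with $F(0)=\Fcl$ and $X(0)=0$, that have the following properties.
\begin{enumerate}
\item The functional $F(\lambda)$ is invariant and normalized, and it satisfies the quantum master equation $\Ob_\lambda(F(\lambda))=0$.
\item It is fixed by the renormalization group, with no change in the coupling:
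\[ G_{X(\lambda)}\Sc W_\lambda(F(\lambda))=F(\lambda). \]
\item Its coefficient $F_{g,\ell}$ of $\kappa^g\lambda^\ell$ satisfies $\|F_{g,\ell}\|_{\rho,1}\leq C(2g)!\,\lambda_*^{-\ell}$.
\item Let $\tilde F(\lambda)$ be any normalized formal power series solution of the quantum master equation with $\tilde F(0)=\Fcl$. Suppose that it satisfies a renormalization group equation
\[ \tilde F(e^{2\tilde z}\lambda)=\cR(\lambda,\tilde F(\lambda),\tilde z,\tilde X), \]
for some formal series $\tilde z$ and $\tilde X$ without constant terms. Then $\tilde z=0$, and $\tilde F$ is the Taylor series of $F$.
\end{enumerate}
\end{theorem}

The proof occupies the next three subsections.

\subsection{Construction of the interaction}

We allow the coupling to change, and we also allow a counterterm $e\in\Ker(\nor)\otimes\K$. In return, we impose only finitely many components of the master equation. Consider the following equations for $(F,z,X,e)$, with $F$ invariant:
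\begin{equation} \label{eqn_system}
F=\cR(\lambda,F,z,X)+e,\qquad\nor(TF-I)=0,\qquad\Pi T\Ob_\lambda(F)=0.
\end{equation}

\begin{prop} \label{prop_IFT}
For small $\lambda$, the system \eqref{eqn_system} has a unique solution near $(\Fcl,0,0,0)$, and this is holomorphic in $\lambda$. For each $m$, its Taylor polynomial is the unique solution modulo $\lambda^{m+1}$ with that constant term.
\end{prop}

\begin{proof}
The equations hold at $\lambda=0$, by Lemma \ref{lem_classical} and Proposition \ref{prop_QMEflow}. Their linearization there is
\[ (f,z,X,e)\longmapsto\Bigl((1-\Lambda_0)f-\eta(z,X)-e,\ \nor(Tf),\ \tilde\s\,Tf\Bigr), \]
where $\eta(z,X)=z(2-\n)\Fcl+d_{\Fcl}X$. Note that $T\eta$ is the isomorphism \eqref{eqn_cocycles}.

We claim that the linearization is invertible. By Theorem \ref{thm_cohomology}, the last two components may be prescribed arbitrarily, and they determine $Tf$. By \eqref{eqn_splitting}, the image under $T$ of the first component then determines $z$, $X$ and $e$. What remains is an equation in $\Ker T$, where $1-\Lambda_0$ is invertible by Proposition \ref{prop_spectrum}. The holomorphic implicit function theorem now applies. The same inverse determines a formal solution one order at a time.
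\end{proof}

It remains to show that $e$, $z$ and $\Ob_\lambda(F)$ vanish for this solution. They are holomorphic, so it suffices to show that they are divisible by every power of $\lambda$. They are divisible by $\lambda$. Suppose that they are divisible by $\lambda^m$, where $m\geq1$, and work over
\[ R:=\K[\lambda]/(\lambda^{m+1}). \]
Write $e=\lambda^me_m$, $z=\lambda^mb$ and $\Ob_\lambda(F)=\lambda^mo_m$. Note that $e^{2z}\lambda=\lambda$ in $R$.

\subsection{Vanishing of the anomaly}

\begin{prop} \label{prop_anomaly}
We have $e_m=0$ and $o_m=0$.
\end{prop}

\begin{proof}
The identity $d_F\Ob_\lambda(F)=0$ shows that $To_m$ is a cocycle for $\tilde\s$. It is a coboundary because $H^1$ vanishes, and it is annihilated by $\Pi$ by \eqref{eqn_system}. Hence $To_m=0$.

Equation \eqref{eqn_RQME} gives $\Ob_\lambda(F-e)=\Lambda\Ob_\lambda(F)$ over $R$. The coefficient of $\lambda^m$ in this equation is
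\[ o_m-d_{\Fcl}e_m=\Lambda_0o_m. \]
Applying $T$, we find that $\tilde\s e_m=0$. Thus $e_m=0$, by \eqref{eqn_splitting}. Now $o_m$ is a fixed vector of $\Lambda_0$ in $\Ker T$, so it vanishes by Proposition \ref{prop_spectrum}.
\end{proof}

\subsection{Vanishing of the beta function}

Over $R$, the functional $F$ now satisfies the quantum master equation and is fixed by $\cR$. Hence $\Lambda$ commutes with $d_F$. We must show that $b=0$.

\subsubsection{Spectral modules}

On each $\B_{\rho,a}$, the operator $\Lambda$ is a holomorphic perturbation of $\Lambda_0$. It therefore has a holomorphic Riesz projection associated to each eigenvalue $\mu$ of Proposition \ref{prop_spectrum}. Modulo $\lambda^{m+1}$, this splits $\B_\infty[\lambda]/(\lambda^{m+1})$ into a \emph{spectral module}, on which $\Lambda-\mu$ is nilpotent, and a complement, on which $\Lambda-\mu$ is invertible. These are the kernel and image of a high power of $\Lambda-\mu$. They are therefore respected by every operator that commutes with $\Lambda$.

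The spectral module is free over $R$, and modulo $\lambda$ it is the space of classical words of the corresponding dimension. Under this identification $d_F$ reduces to $\s$. The same statements hold if we set $\eps=0$, adjoin $\xi$, divide by the ideal $(v)$, or restrict to the terms divisible by a power of $\eps$, since $\Lambda$ respects these operations.

For the moment, set $\eps=0$, and write $d$ for the resulting differential. Let $\mathcal{E}^k_\delta$ be the spectral module for $M^{-\delta}$, in the local operators of ghost number $k$ that are even under charge conjugation. The words of dimension two contain the traceless symmetric representation of $\Spin(6)$ once in ghost number zero, as $\tr(\phi\phi)$. They do not contain it in ghost number minus one. In ghost number one it occurs only as $\tr(\phi\phi c)$, which is odd under charge conjugation. Hence there are cocycles $B(f)\in\mathcal{E}_2^0$, depending linearly and equivariantly on a traceless quadratic form $f$, that reduce to $\tr f(\phi)$. They span a free submodule of the cohomology, and by Schur's lemma
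\begin{equation} \label{eqn_theta}
\Lambda B(f)=M^{-2}(1+\theta)B(f),\qquad\text{for some }\theta\in\lambda R.
\end{equation}
We will calculate $\theta$ in two ways.

\subsubsection{The running of the coupling}

\begin{lemma} \label{lem_running}
We have $\theta=2mb\lambda^m$.
\end{lemma}

\begin{proof}
We restore $\eps$. The operator $\mathsf{e}:=2\lambda\partial_\lambda+\n-2$ preserves the ideal $(\lambda^{m+1})$. Set $Y:=\mathsf{e}F$. By \eqref{eqn_coupling} we have $d_FY=\mathsf{e}\Ob_\lambda(F)=0$. Now apply $\mathsf{e}$ to the equation $F=\cR(\lambda,F,z,X)$. Using \eqref{eqn_coupling} again, and the fact that the derivative in $X$ is a coboundary, we find that
\[ Y=\Lambda Y+2\lambda(\partial_\lambda z)(2-\n)F=\Lambda Y-2mb\lambda^mY \]
in cohomology. Thus $\Lambda[Y]=(1+2mb\lambda^m)[Y]$. Modulo $\lambda$, the class $[Y]$ is that of $(\n-2)I$, which generates the classical $H^0$.

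Next, adjoin $\xi$ to the local operators, with the differential $d_F+\xi\cdot\partial-v\cdot\partial/\partial\xi$, and let $\Lambda$ multiply $\xi$ by $M$. The two maps \eqref{eqn_descent} are defined by the same formulas as before, and they commute with $\Lambda$. Restrict them to the spectral modules for the eigenvalue one, with the symmetry conditions of Lemma \ref{lem_reduced} on the middle and right terms. These are complexes of free $R$-modules, and the maps are quasi-isomorphisms modulo $\lambda$. They are therefore quasi-isomorphisms.

By Lemma \ref{lem_reduced}, the complex on the right has ranks $1$, $2$ and $0$ in ghost numbers three, four and five. In ghost number four, the terms of order at least four in $\eps$ form a submodule of rank one, and there are no terms of order at least five. This submodule is stable under $\Lambda$. It is spanned by an element whose leading term in $\eps$ is $B(y^2-\bar y^2)$. Each of the four factors of $\eps$ scales by $M^{1/2}$, so by \eqref{eqn_theta} the operator $\Lambda$ acts on it by $1+\theta$. The last statement of Lemma \ref{lem_reduced} shows that this submodule maps isomorphically onto $H^4$.

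It follows that the cohomology containing $[Y]$ is free of rank one, and that $\Lambda$ acts on it by $1+\theta$. Since $[Y]$ is a generator, the two eigenvalues agree.
\end{proof}

\subsubsection{The conserved current}

\begin{lemma} \label{lem_protected}
We have $\theta=0$.
\end{lemma}

\begin{proof}
We work with the $d$-cohomology of local operators, at $\eps=0$. Expand the identities $d_F^2=v\cdot\partial$ and $\Lambda d_F=d_F\Lambda$ in powers of $\eps$. They show that the terms of $d_F$ that are linear in $\eps$ induce sixteen supercharges $q$ on this cohomology, that these satisfy the supertranslation relations, and that $\Lambda q=M^{-1/2}q\Lambda$.

Let $q_1,q_2$ be the supercharges of weight $-(\frac12,\frac12,\frac12)$, and let $\bar q_1,\bar q_2$ be those of the opposite weight. We normalize them so that the only nonzero anticommutators between them are $q_\alpha\bar q_\beta+\bar q_\beta q_\alpha=\partial_{\alpha\beta}$, where the $\partial_{\alpha\beta}$ are the four translations in spinor notation. Set
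\[ B:=B(Z_1\bar Z_2)\qquad\text{and}\qquad J_{\alpha\beta}:=(q_\alpha\bar q_\beta-\bar q_\beta q_\alpha)B. \]

\emph{The current $J$ is conserved.} The class $q_1q_2B$ has dimension three and weight $(0,-2,-1)$. Every letter satisfies $\sum|w_k|\leq\delta$, with equality only for undifferentiated $\phi$, $\psi$ and $c$. It follows that the only word of ghost number zero with this dimension and weight is $\tr(\bar Z_2\bar Z_2\bar Z_3)$. This is odd under charge conjugation, so $q_1q_2B=0$. In the same way, $\bar q_1\bar q_2B=0$. The anticommutation relations give
\[ 0=2\,[\bar q_1\bar q_2,q_1q_2]B=\partial_{11}J_{22}+\partial_{22}J_{11}-\partial_{12}J_{21}-\partial_{21}J_{12}=:\partial\cdot J. \]

\emph{Its charge scales by $1+\theta$.} There are no words of ghost number minus one and dimension three. Hence $J$ has a unique representative in $\mathcal{E}^0_3$, and this satisfies $\Lambda J=M^{-3}(1+\theta)J$. We have $\partial\cdot J=dx$ for some $x\in\mathcal{E}_4^{-1}$ of weight $(1,-1,0)$. The words of this dimension, ghost number and weight have the form $\tr(\phi^*\phi)$ or $\tr(\psi^*\psi)$. The free differential $Q$ replaces the antifield by $\partial^2\phi$ or $\Gamma_\mu\partial_\mu\psi$, and so it is injective on them. Thus $x$ is unique, and $\Lambda x=M^{-4}(1+\theta)x$. The functional $\Xi:=\int x$ therefore satisfies
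\[ d\,\Xi=0\qquad\text{and}\qquad\Lambda\Xi=(1+\theta)\Xi. \]

\emph{Its charge acts nontrivially.} Classically $\bar q_\beta Z_1=0$ and $q_\alpha\bar Z_2=0$, since there are no fermions of the required weights. The part of $J$ that is quadratic in the scalars is therefore $\tr(Z_1\partial\bar Z_2-\bar Z_2\partial Z_1)$, modulo $\lambda$. Its divergence contains $\tr(Z_1\partial^2\bar Z_2)$, so $x$ contains a nonzero multiple of $\tr(Z_1Z_2^*)$, where $Z_2^*$ is the antifield conjugate to $Z_2$. Hence the classical bracket with $\Xi$ takes $Z_2$ to a nonzero multiple of $Z_1$.

By \eqref{eqn_bracket}, the class of $\{\Xi,B(Z_2^2)\}$ is an eigenvector of $\Lambda$ with eigenvalue $M^{-2}(1+\theta)^2$. It therefore lies in the cohomology of $\mathcal{E}_2$. Its weight is $(1,1,0)$, so it is a multiple of $B(Z_1Z_2)$, and the multiple is a unit of $R$ by the previous paragraph. Comparing with \eqref{eqn_theta}, we obtain $(1+\theta)^2=1+\theta$. Thus $\theta=0$.
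\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Lemmas \ref{lem_running} and \ref{lem_protected} show that $b=0$. Together with Proposition \ref{prop_anomaly}, this completes the induction. Hence $e$, $z$ and $\Ob_\lambda(F)$ vanish identically for the solution of Proposition \ref{prop_IFT}, which proves (1) and (2). After shrinking the disc, (3) is Cauchy's estimate.

For (4), suppose that $\tilde z$ is divisible by $\lambda^m$. Then $e^{2\tilde z}\lambda=\lambda$ modulo $\lambda^{m+1}$, so $(\tilde F,\tilde z,\tilde X,0)$ solves \eqref{eqn_system} modulo $\lambda^{m+1}$. By Proposition \ref{prop_IFT}, it agrees with $(F,0,X,0)$ to that order. The claim follows by induction.
\end{proof}

\begin{rem}
The variable $\kappa$ enters only through loops, with $g(\m)\leq\ell(\m)$. The recursion in Proposition \ref{prop_IFT} then shows that $F_{g,\ell}=0$ for $g>\ell$. We may therefore substitute $\kappa=N^{-2}$ in each order of $\lambda$. This gives a supersymmetric formal quantization with vanishing beta function for every gauge group $SU(N)$.
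\end{rem}

\subsection{Scaling dimensions of local operators}

The scaling dimensions at a fixed point are defined by the eigenvalues of the linearized flow. Those of the gauge-invariant operators are obtained by passing to the $d$-cohomology in ghost number zero, at $\eps=0$. Let $V_\delta$ be the classical space of gauge-invariant multi-trace operators of dimension $\delta$, modulo the equations of motion.

\begin{theorem} \label{thm_operators}
For every $\delta$ there are $\lambda_\delta,C_\delta>0$ such that the following holds for $|\lambda|<\lambda_\delta$. The cohomology in ghost number zero of the spectral subspace of $\Lambda$ near $M^{-\delta}$ may be identified holomorphically with $V_\delta\otimes\K$. On this space $\Lambda=M^{-\mathcal{D}}$, where the dilatation operator $\mathcal{D}$ has an expansion
\[ \mathcal{D}=\delta+\sum_{g\geq0,\ \ell\geq1}\kappa^g\lambda^\ell\,\mathcal{D}_{g,\ell},\qquad\|\mathcal{D}_{g,\ell}\|\leq C_\delta\,(2g)!\,\lambda_\delta^{-\ell}. \]
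In particular, every planar scaling dimension is a convergent Puiseux series in $\lambda$. The dimension of the Konishi operator $\tr(\phi\cdot\phi)$ is a convergent power series in each genus, and the operators $B(f)$ have dimension exactly two.
\end{theorem}

\begin{proof}
For small $\lambda$, the Riesz projections near $M^{-\delta}$ are holomorphic, and their ranges are free $\K$-modules of finite rank in each ghost number. These ranges are the same in $\B_{\rho,1}$ and in $\B_{\rho/C_0,2}$, because the inclusion commutes with $\Lambda$ and is an isomorphism on them at $\lambda=0$. The differential $d$ maps the first space to the second and commutes with $\Lambda$. In any bounded range of ghost numbers we thus obtain a holomorphic family of finite free complexes with an action of $\Lambda$.

At $\lambda=0$ this is the BRST complex of local operators of dimension $\delta$. For a semisimple gauge algebra $\mathfrak{g}$, the cohomology of that complex is $V_\delta\otimes H^\bullet(\mathfrak{g})$; see \cite{BBH}. We apply this to $\mathfrak{sl}_N$ with $N$ large, and find that the cohomology vanishes in degrees $\pm1$. By the homological perturbation lemma, the cohomology in degree zero is therefore a holomorphic family of free modules with fiber $V_\delta\otimes\K$. On it, $M^\delta\Lambda$ is holomorphic and close to the identity. Taking its logarithm and applying Cauchy's estimate gives the expansion.

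The eigenvalues of a holomorphic matrix are convergent Puiseux series. The Konishi operator spans the $\cG$-invariant part of $V_2$, so its dimension is a single entry of $\mathcal{D}$. The last statement is Lemma \ref{lem_protected}, which holds for every $m$.
\end{proof}

\appendix
\section{Counting ribbon graphs}

The estimate below allows the vertices to carry any number of traces, and it is uniform in the genus.

\begin{lemma} \label{lem_count}
Fix $m$ vertices, with a permutation of the legs of each, and with $n$ legs in total. Then
\[ \sum_{\m}\frac{1}{(2g(\m))!}\leq m!\,54^n, \]
where the sum is over all connected partial matchings, and $g(\m)$ is defined by \eqref{eqn_genus}.
\end{lemma}

\begin{proof}
Every such matching contains a spanning tree $\tau$. Suppose that $m\geq2$, and that the vertices have $n_1,\ldots,n_m$ legs. By Cayley's formula, the number of possible trees is at most
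\[ \sum_{d_1,\ldots,d_m\geq1}\frac{(m-2)!}{\prod(d_k-1)!}\prod_k\frac{n_k!}{(n_k-d_k)!}\leq(m-2)!\prod_kn_k2^{n_k-1}\leq m!\,3^n. \]

Fix $\tau$ and set $\pi:=\sigma\tau$, so that $\cyc(\pi)=\cyc(\sigma)-(m-1)$. For any partial matching $\m'$, define
\[ 2g_\pi(\m'):=\cyc(\pi)+|\m'|-\cyc(\pi\m'). \]
Then $g(\m)=g_\pi(\m\setminus\tau)$. Multiplication by a transposition either splits a cycle or merges two cycles. Adding a pair to $\m'$ therefore leaves $g_\pi$ unchanged in the first case, and increases it by one in the second.

If $g_\pi(\m')=0$, then each pair lies in one cycle of $\pi$, and no two pairs cross. Cut each cycle at a fixed point. Such a matching is then determined by recording whether each leg opens a pair, closes a pair or is unmatched. There are at most $3^n$ of them.

Now suppose that $g_\pi(\m')=g$, and let $\m_1\subset\m'$ be minimal with $g_\pi(\m_1)=g$. If some pair of $\m_1$ met two different cycles of $\pi\m_1$, then we could remove it without changing the genus. Hence every cycle of $\pi\m_1$ is stable under $\m_1$, and so is a union of cycles of $\pi$. This gives $\cyc(\pi\m_1)\leq\cyc(\pi)$, and therefore $|\m_1|\leq2g$. The remaining pairs of $\m'$ have genus zero with respect to $\pi\m_1$.

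The number of matchings with $j$ pairs is $\binom{n}{2j}(2j-1)!!$. For $j\leq2g$ and $j\leq n/2$, we have $(2j-1)!!\leq2^jj!\leq2^{n/2}(2g)!$. The number of matchings $\m'$ of genus $g$ is thus at most
\[ 2^n\cdot2^{n/2}(2g)!\cdot3^n\leq9^n(2g)!. \]
Since $g\leq n/2$ takes at most $2^n$ values, the sum is at most $m!\,(3\cdot9\cdot2)^n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} G. Barnich, F. Brandt, M. Henneaux; \emph{Local BRST cohomology in gauge theories.} Phys. Rep. 338 (2000), 439--569.

\bibitem{BBS} L. Baulieu, G. Bossard, S. Sorella; \emph{Finiteness properties of the $\mathcal{N}=4$ super-Yang-Mills theory in supersymmetric gauge.} Nuclear Phys. B 753 (2006), 252--272.

\bibitem{BES} N. Beisert, B. Eden, M. Staudacher; \emph{Transcendentality and crossing.} J. Stat. Mech. (2007), P01021.

\bibitem{BLN} L. Brink, O. Lindgren, B. Nilsson; \emph{The ultraviolet finiteness of the $N=4$ Yang-Mills theory.} Phys. Lett. B 123 (1983), 323--328.

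\bibitem{Cos} K. Costello, \emph{Renormalization and effective field theory.} Math. Surveys Monogr. 170, American Mathematical Society, 2011.

\bibitem{DDDP} L. Dixon, J. Drummond, C. Duhr, J. Pennington; \emph{The four-loop remainder function and multi-Regge behavior at NNLLA in planar $\mathcal{N}=4$ super-Yang-Mills theory.} \texttt{arXiv:1402.3300}.

\bibitem{ESaW} R. Eager, I. Saberi, J. Walcher; \emph{Nilpotence varieties.} Ann. Henri Poincar\'e 22 (2021), 1319--1376.

\bibitem{ESW} C. Elliott, P. Safronov, B. Williams; \emph{A taxonomy of twists of supersymmetric Yang-Mills theory.} Selecta Math. 28 (2022), Paper No. 73.

\bibitem{FHH} M. Fr\"ob, J. Holland, S. Hollands; \emph{All-order bounds for correlation functions of gauge-invariant operators in Yang-Mills theory.} \texttt{arXiv:1511.09425}.

\bibitem{GN} G. Gallavotti, F. Nicol\`o; \emph{Renormalization theory in four-dimensional scalar fields, I and II.} Comm. Math. Phys. 100 (1985), 545--590; 101 (1985), 247--282.

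\bibitem{GMR} A. Giuliani, V. Mastropietro, S. Rychkov; \emph{Gentle introduction to rigorous renormalization group: a worked fermionic example.} J. High Energy Phys. (2021), no. 1, 026.

\bibitem{Ham1} A. Hamilton, \emph{Noncommutative effective field theories and the large $N$ correspondence.} \texttt{arXiv:2505.13678}.

\bibitem{Ham2} A. Hamilton, \emph{The Batalin-Vilkovisky formalism in noncommutative effective field theory.} \texttt{arXiv:2505.15938}.

\bibitem{HTW} R. Howe, E-C. Tan, J. Willenbring; \emph{Stable branching rules for classical symmetric pairs.} Trans. Amer. Math. Soc. 357 (2005), 1601--1626.

\bibitem{KNN} J. Koplik, A. Neveu, S. Nussinov; \emph{Some aspects of the planar perturbation series.} Nuclear Phys. B 123 (1977), 109--131.

\bibitem{Mal} J. Maldacena, \emph{The large $N$ limit of superconformal field theories and supergravity.} Adv. Theor. Math. Phys. 2 (1998), 231--252.

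\bibitem{Man} S. Mandelstam, \emph{Light-cone superspace and the ultraviolet finiteness of the $N=4$ model.} Nuclear Phys. B 213 (1983), 149--168.

\bibitem{MS} M. Movshev, A. Schwarz; \emph{Supersymmetric deformations of maximally supersymmetric gauge theories.} J. High Energy Phys. (2012), no. 9, 136.

\bibitem{Riv} V. Rivasseau, \emph{Construction and Borel summability of planar 4-dimensional Euclidean field theory.} Comm. Math. Phys. 95 (1984), 445--486.

\bibitem{She} S. Shenker, \emph{The strength of nonperturbative effects in string theory.} Random surfaces and quantum gravity (Carg\`ese, 1990), 191--200, Plenum, 1991.

\bibitem{SW} M. Sohnius, P. West; \emph{Conformal invariance in $N=4$ supersymmetric Yang-Mills theory.} Phys. Lett. B 100 (1981), 245--250.

\bibitem{tH74} G. 't~Hooft, \emph{A planar diagram theory for strong interactions.} Nuclear Phys. B 72 (1974), 461--473.

\bibitem{tH82} G. 't~Hooft, \emph{On the convergence of planar diagram expansions.} Comm. Math. Phys. 86 (1982), 449--464.

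\bibitem{tH83} G. 't~Hooft, \emph{Rigorous construction of planar diagram field theories in four dimensional Euclidean space.} Comm. Math. Phys. 88 (1983), 1--25.

\bibitem{Weg} F. Wegner, \emph{Some invariance properties of the renormalization group.} J. Phys. C 7 (1974), 2098--2108.

\bibitem{Whi} P. White, \emph{Analysis of the superconformal cohomology structure of $N=4$ super Yang-Mills.} Classical Quantum Gravity 9 (1992), 413--444.

\end{thebibliography}
\end{document}
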